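\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\title{Integral canonical models for automorphic vector bundles of arbitrary type and level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zp}{{\mathbb{Z}_p}}
\newcommand{\Qp}{{\mathbb{Q}_p}}
\newcommand{\Qpb}{\bar{\mathbb{Q}}_p}
\newcommand{\Zpb}{\bar{\mathbb{Z}}_p}
\newcommand{\Af}{\mathbb{A}^\infty}
\newcommand{\D}{\mathbb{D}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
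\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fX}{\mathfrak{X}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}

\begin{document}

\begin{abstract}
We construct integral canonical models for the standard principal bundle, and hence for automorphic vector bundles, for every Shimura datum and every neat level. The models are defined over the whole ring of integers of the reflex field, extend over the boundary, and induce the Breuil--Kisin--Fargues lattice at every $p$-adic point for every prime $p$. This property determines them up to modification of the base. The base is a proper stack with finite stabilisers, and an example shows that it cannot always be a scheme.
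\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Holomorphic automorphic forms are sections of vector bundles on Shimura varieties, and by work of Harris \cite{har} and Milne \cite{milne} these automorphic vector bundles have canonical models over number fields. All of them come from one torsor, the standard principal bundle. Questions about congruences, periods and heights call for a model of this torsor over a ring of integers.

Lovering \cite{lov} showed how $p$-adic Hodge theory picks out such a model. The fibre of a flat automorphic bundle at a $p$-adic point is $D_{dR}$ of a Galois representation. When the representation is crystalline, Breuil--Kisin theory gives a lattice in this fibre, and a canonical model is required to induce these lattices. He constructed canonical models, lying over the smooth models of Kisin \cite{kis}, for Shimura data of abelian type whose connected centre splits over a CM field, after inverting all primes at which the level is not hyperspecial.

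This has since been extended in several directions. In abelian type and at hyperspecial level, Imai, Kato and Youcis \cite{iky} refined the torsor to a prismatic $F$-crystal, and Wu \cite{wu} extended it to toroidal compactifications. In abelian type and at parahoric level, related torsors occur in the local model diagrams of Kisin, Pappas and Zhou \cite{kpz}. Madapusi and Youcis \cite{my} obtain the prismatic refinement in pre-abelian type at odd hyperspecial primes and, following Bakker, Shankar and Tsimerman \cite{bst}, in any type at sufficiently large primes. At the remaining primes Pila, Shankar and Tsimerman \cite{pst} construct norms which agree with those of a model up to bounded factors.

Here we remove the conditions on the type, the level and the prime together. Let $(G,\fX)$ be any Shimura datum, $E$ its reflex field and $K\subset G(\Af)$ any neat open compact subgroup. The standard principal bundle $P_K\to\Sh_K$ is a torsor under a central quotient $G^c$ of $G$, and it has a canonical extension $\bar P_K$ to any smooth projective compactification $\overline{\Sh}_K$ with strict normal crossings boundary. Choose a smooth affine model $\cG/\Z$ of $G^c$, with parahoric identity component at every prime, such that $K$ maps into $\cG(\hat\Z)$. This is possible for every $K$.

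At a point $x\in\Sh_K(\Qpb)$, each representation $V$ of $\cG_\Zp$ gives a lattice in a de Rham Galois representation. It need not be crystalline, but it has a Breuil--Kisin--Fargues module, which cuts out a lattice in the de Rham fibre. Call a point of $P_K(\Qpb)$ above $x$ an \emph{integral frame} if it identifies each $V$ with this lattice.

\begin{thm*}
There is a normal, flat, quasi-projective $\cO_E$-scheme $\cP$ with an action of $\cG$ and with generic fibre $\bar P_K$, having the following properties.
\begin{enumerate}
\item For every prime $p$, a point of $P_K(\Qpb)$ lies in $\cP(\Zpb)$ if and only if it is an integral frame.
\item The quotient $\cS=[\cP/\cG]$, a model of $\overline{\Sh}_K$, is a proper $\cO_E$-stack with finite diagonal and projective coarse space.
\item For some $N$, $\cS[1/N]$ is a smooth projective scheme with relative normal crossings boundary, over which the connection extends with logarithmic poles.
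\end{enumerate}
\end{thm*}

Over a given base the torsor is unique, and any two such bases are dominated by a third. The resulting system of models is functorial and carries the Hodge filtration, so it gives integral models of automorphic vector bundles and canonical $\cO_E$-lattices in spaces of automorphic forms. One would like $\cS$ always to be a scheme, but this is false already for the modular curve of level $3$ (\ref{example}). We do not control $N$, and at primes dividing $N$ we make no claim about the singularities of $\cS$ or the integrality of the connection.

The main step has nothing to do with Shimura varieties. Its precise form is (\ref{local}).

\begin{thm*}
Consider a de Rham $\cG(\Zp)$-local system on a smooth variety over $\Qp$, with unipotent monodromy along a normal crossings boundary. The canonical extension of its de Rham torsor has an open adic subspace which surjects onto the base, boundary included, and whose classical points away from the boundary are integral frames.
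\end{thm*}

Let us outline the proofs. Away from the boundary we start from the relative $p$-adic monodromy theorem, recently proved by Du \cite{du} after work of Shimizu \cite{shi} near classical points and of Diao, Moon and Yao \cite{dmy} on curves. It describes the Breuil--Kisin--Fargues modules in families after inverting $p$. We recover the integral structure on a product of points, a device used systematically by Gleason \cite{gle}, and show that it descends.

Near the boundary we prove that the lattice is constant on a punctured disc whose radius depends only on the rank and the weights. The argument uses the method of Tate and Sen. It is related to the results of \cite{shi} and \cite{dy} on discs and log points, but we need the lattice itself, and a radius which is uniform in families. Both cases rest on an elementary truncation of crystalline periods (\ref{trunc}), in the spirit of Wach \cite{wach}.

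To obtain one model of finite type over $\cO_E$ we must also show that a spread out model has the right lattices at almost all primes. As in \cite{pst}, we use the Fontaine--Laffaille modules of Esnault and Groechenig and normalise at a special point, where Lovering's argument applies. The local models are then patched by compactness of a Riemann--Zariski space. The results we quote from \cite{du}, \cite{gy} and \cite{eg1} are cited from preprints, and are stated in (\ref{monodromy}) and (\ref{eg}).

\section{Lattices in de Rham local systems}

\subsection{Breuil--Kisin--Fargues modules and lattices}

\subsubsection{}
Fix a prime $p$ and let $C$ be the completion of $\Qpb$. A $p$-adic field is a finite extension of $\Qp$, and rigid spaces are regarded as adic spaces. Put
$$A=W(\cO_{C^\flat}),\qquad \pi=[\epsilon]-1,\qquad \xi=\pi/\varphi^{-1}(\pi),\qquad t=\log[\epsilon].$$
For $s>0$ let $|\cdot|_s$ be the multiplicative Gauss norm with $|p|_s=p^{-1}$ and $|[p^\flat]|_s=p^{-s}$. Let $B^+$ be the completion of $A[1/p]$ for $|\cdot|_1$. Its unit ball is $A_{\max}$, the $p$-adic completion of $A[\xi/p]$. The ring $B^+$ has a Frobenius, contains $A_{crys}$, embeds in $B_{dR}^+$, and has $t/\pi$ as a unit; see \cite[Ch. 1]{ff}. For a perfectoid $\cO_C$-algebra $R^+$ we write $A(R^+)$, $A_{\max}(R^+)$ and so on for the analogous rings.

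Each $\varphi^j(\pi)$ with $j\geq 0$ is a uniformiser of $B_{dR}^+$, and $\pi A=\bigcap_{j\ge0}\ker(\theta\varphi^j)$ by \cite[5.1.3]{fon}. Therefore
\begin{equation}\label{fontaine}
A=\{a\in A[1/\pi]:\varphi^j(a)\in B_{dR}^+\text{ for all }j\ge0\}=A[1/\pi]\cap B^+.
\end{equation}

A \emph{pair} $(T,\Xi)$ is a finite free $\Zp$-module $T$ with a $B_{dR}^+$-lattice $\Xi\subset T\otimes B_{dR}$. It is \emph{bounded by $h$} if $\xi^hT\otimes B_{dR}^+\subset\Xi\subset\xi^{-h}T\otimes B_{dR}^+$. A \emph{Breuil--Kisin--Fargues module} is a finite free $A$-module $M$ with an isomorphism $(\varphi^*M)[1/\varphi(\xi)]\cong M[1/\varphi(\xi)]$.

\begin{thm}[Fargues; {\cite[4.26, 4.28]{bms}}]
Sending $M$ to $T=(M\otimes W(C^\flat))^{\varphi=1}$ and $\Xi=M\otimes B_{dR}^+$ is a tensor equivalence from Breuil--Kisin--Fargues modules to pairs. One has $M[1/\pi]=T\otimes A[1/\pi]$.
\end{thm}

\subsubsection{}
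The elements $\varphi^i(\xi)$ with $i\ge1$ are units of $B_{dR}^+$, so $\varphi^j$ takes a basis of $M$ to a basis of $\Xi$. Hence \eqref{fontaine} gives
\begin{equation}\label{formula}
M=\{m\in T\otimes A[1/\pi]:\varphi^j(m)\in\Xi\text{ for all }j\ge0\}.
\end{equation}
If the pair is bounded by $h$, it follows that $\pi^hT\otimes A\subset M\subset\pi^{-h}T\otimes A$. We define the $\cO_C$-lattice
$$\D(T,\Xi)=M/\xi M\subset\Xi/\xi\Xi.$$
It is functorial and commutes with tensor products and duals.

When $T$ is a lattice in a de Rham representation of $\Gal(\Qpb/L)$, for a $p$-adic field $L$, we take $\Xi=D_{dR}(T[1/p])\otimes_LB_{dR}^+$ and obtain a lattice
$$\D(T)\subset D_{dR}(T[1/p])\otimes_LC,$$
which does not change when $L$ is enlarged. If $T$ is crystalline, this is the extension to $\cO_C$ of the Breuil--Kisin lattice used in \cite[\S4.1]{lov}, by \cite[4.34]{bms}.

\begin{lem}\label{trunc}
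For every $R^+$ and $k\geq 1$ we have $p^{2k}A_{\max}(R^+)\subset A(R^+)+\pi^kA_{\max}(R^+)$.
\end{lem}
\begin{proof}
Put $u=\xi/p$. Since $\xi\equiv p$ modulo $\varphi^{-1}(\pi)$, the element $p^2(u^2-u)=\xi(\xi-p)$ lies in $\pi A$. An element of $A_{\max}(R^+)$ is a restricted power series in $u$ over $A(R^+)$. Divide it by the monic polynomial $(u^2-u)^k$. The remainder has degree less than $2k$, and the claim follows on multiplying by $p^{2k}$.
\end{proof}

\begin{lem}\label{approx}
Let $(T,\Xi)$ be bounded by $h$, and let $m\in T\otimes B^+[1/\pi]$ satisfy $\varphi^j(m)\in\Xi$ for all $j\ge0$. Suppose $m_0\in T\otimes A[1/\pi]$ and $m-m_0\in\pi^{h+1}T\otimes B^+$. Then $m_0\in M$, and the image of $m$ in $\Xi/\xi\Xi$ lies in $\D(T,\Xi)$.
\end{lem}
\begin{proof}
Every $\varphi^j(m-m_0)$ lies in $\xi^{h+1}T\otimes B_{dR}^+\subset\xi\Xi$. Apply \eqref{formula}.
\end{proof}

\begin{lem}\label{rigid}
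Let $(\Z_p^n,\Xi)$ and $(\Z_p^n,\Xi')$ be bounded by $h$. Let $g\in t^{-2h}M_n(B^+)$ satisfy
$$\varphi(g)=g,\qquad g\Xi\subset\Xi',\qquad |g-1|_1\le p^{-8h-2}.$$
Then $g$ carries $\D(\Z_p^n,\Xi)$ into $\D(\Z_p^n,\Xi')$.
\end{lem}
\begin{proof}
Let $m$ lie in the module of the first pair. Then $\varphi^j(gm)=g\varphi^j(m)\in\Xi'$, and $\pi^{3h}(gm-m)$ has entries in $p^{8h+2}A_{\max}$. By (\ref{trunc}) with $k=4h+1$, the entries of $gm$ lie in $A[1/\pi]+\pi^{h+1}B^+$. Now use (\ref{approx}).
\end{proof}

\subsection{The local theorem}

\subsubsection{}\label{setup}
Let $\cG/\Zp$ be a smooth affine group scheme with connected reductive generic fibre and parahoric identity component $\cG^\circ$. Representations of $\cG$ are taken on finite free $\Zp$-modules. Let $\bar Y$ be a smooth variety over $\Qp$, not necessarily geometrically connected, and let $Y$ be the complement of a strict normal crossings divisor. Suppose given a pro-\'etale $\cG(\Zp)$-torsor on $Y$ whose associated local systems $\bL(V)$, for $V\in\Rep\cG$, are de Rham and have unipotent geometric monodromy along the boundary.

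By \cite[\S3.2]{dllz}, $V\mapsto D_{dR,\log}(\bL(V))$ is a tensor functor to vector bundles on $\bar Y^{ad}$ with integrable logarithmic connection and nilpotent residues. It commutes with pullback, and its fibre at $y\in Y(\Qpb)$ is $D_{dR}$ of the stalk. Let $\bar P\to\bar Y^{ad}$ be the corresponding $\cG_\Qp$-torsor. A point $e\in\bar P(\Qpb)$ above $y\in Y(\Qpb)$ is an \emph{integral frame} if
$$e(V\otimes\cO_C)=\D(\bL(V)_y)\qquad\text{for all }V\in\Rep\cG.$$
This notion is invariant under $\Gal(\Qpb/\Qp)$.

\begin{lem}\label{orbit}
The integral frames above $y$ form a single nonempty $\cG(\Zpb)$-orbit. Integrality may be checked on any one $V$ for which $\cG\to GL(V)$ is a closed immersion.
\end{lem}
\begin{proof}
Trivialise the \'etale torsor at $y$. Each $V\in\Rep\cG^\circ$ then underlies a pair, with module $M(V)$. The tensor functor $M(-)$ is exact after inverting $\pi$. It is also exact after inverting $p$, since exact sequences in $\Rep\cG^\circ$ split rationally. It therefore defines a $\cG^\circ$-torsor on the complement of the closed point of $\Spec A$. By Ansch\"utz's theorem \cite{ans}, torsors under parahoric group schemes on this punctured spectrum are trivial. Taking global sections gives a tensor isomorphism $V\otimes A\cong M(V)$.

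Its reduction modulo $\xi$ is a point of $\bar P_y(C)$ with the required property. The $\cG(\cO_C)$-orbit of this point is open, so contains a $\Qpb$-point. The other assertions follow from $\cG(\Qpb)\cap GL(V\otimes\cO_C)=\cG(\Zpb)$.
\end{proof}

\begin{thm}\label{local}
There is an open subspace $O\subset\bar P$ which maps onto $\bar Y^{ad}$, such that every $\Qpb$-point of $O$ lying over $Y$ is an integral frame.
\end{thm}

\subsubsection{}\label{reduction}
Taking unions, it is enough to find for each $z\in\bar Y^{ad}$ such an open set whose image contains $z$. Flat quasi-finite maps of rigid spaces are open, so we may first pull back along one whose image contains $z$. We fix a faithful $V$ as in (\ref{orbit}), of rank $n$, and write $\bL=\bL(V)$ and $\cV=D_{dR,\log}(\bL)$. We choose $h$ so that the Hodge--Tate weights of $\bL$ lie in $[-h,h]$.

\subsection{Interior case}

We need the following three results.

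\begin{thm}\label{monodromy}
Let $\bL$ be a de Rham $\Zp$-local system on a smooth rigid space $U$ over a $p$-adic field.
\begin{enumerate}
\item \textup{(Du \cite{du})} Every point of $U$ has an open neighbourhood with a finite \'etale cover on which $\bL$ is semistable at all classical points.
\item \textup{(Hartl \cite{hartl})} If $U$ is quasi-compact, it has an \'etale cover by the generic fibre of a quasi-compact strictly semistable formal scheme over the integers of some $p$-adic field.
\item \textup{(Guo--Yang \cite{gy})} If $U$ is the generic fibre of such a formal scheme and $\bL$ is semistable at all classical points, then $\bL$ is semistable. That is, there are a locally free log $F$-isocrystal $\cE$ on the special fibre and a $\varphi$-equivariant isomorphism $\bB_{crys}(\cE)\cong\bL\otimes\bB_{crys}$.
\end{enumerate}
\end{thm}

\subsubsection{}
For $z\in Y^{ad}$ we may therefore work on the generic fibre $U$ of a small connected affine formal scheme as in (3). Let $\tilde U=\Spa(R,R^+)$ be its universal pro-finite-\'etale cover, which is affinoid perfectoid. Write $\Gamma$ for its Galois group and $T=\bL(\tilde U)$.

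The value of $\cE$ on $\tilde U$ is a finite projective $B_{crys}^+(R^+)$-module $\cD$ with $\varphi^*\cD\cong\cD$ and $\cD[1/t]=T\otimes B_{crys}(R^+)$. The flat bundle underlying $\cE$ is $\cV$, so by the crystal property $\cD\otimes\bB_{dR}^+$ is the lattice $(\cV\otimes\cO\bB_{dR}^+)^{\nabla=0}$ of \cite[\S7]{sch}. Its reduction modulo $\xi$ is $\cV\otimes R$.

A \emph{marked point} is a map $y:\Spa(C,\cO_C)\to\tilde U$ lifting a point of $U(\Qpb)$. It need not be $C$-linear, which is harmless because the ideals $(\pi)$ and $(\xi)$ are Galois invariant. The fibre of $\cD\otimes\bB_{dR}^+$ at $y$ is the lattice $\Xi_y$ attached to $\bL_y$. Let $M_y$ be the module of $(T,\Xi_y)$.

\begin{lem}\label{coordinates}
There are $c\ge0$ and finitely many $a_i\in T\otimes A(R^+)[1/\pi]$ and $b_i\in T^\vee\otimes A(R^+)[1/\pi]$ such that at every marked point $y$
$$a_i(y)\in M_y,\qquad b_i(y)\in M_y^\vee,\qquad \sum_i a_i(y)\otimes b_i(y)-p^{2c}\id_T\in\pi^{2h}\End(T)\otimes A.$$
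\end{lem}
\begin{proof}
Choose $\alpha_i\in\cD$ and $\beta_i\in\cD^\vee$ with $\sum\alpha_i\otimes\beta_i=\id$. For some $k\ge1$ their coordinates in bases of $T$ and $T^\vee$ lie in $\pi^{-k}B^+(R^+)$. By (\ref{trunc}), for large $c$ we can find $a_i$ and $b_i$ with coordinates in $A(R^+)[1/\pi]$ which are congruent to $p^c\alpha_i$ and $p^c\beta_i$ modulo $\pi^{k+2h}B^+(R^+)$. As $\cD$ and $\cD^\vee$ are stable under $\varphi$, (\ref{approx}) gives the first two assertions. The difference in the third has entries in $A[1/\pi]\cap\pi^{2h}B^+$, which is $\pi^{2h}A$ by \eqref{fontaine}.
\end{proof}

\subsubsection{}
Let $(y_j)_{j\in J}$ be any family of marked points. Put
$$R_J^+=\prod_J\cO_C,\qquad R_J=R_J^+[1/p],\qquad S_J=\Spa(R_J,R_J^+).$$
Then $S_J$ is affinoid perfectoid, it maps to $\tilde U$, and $A(R_J^+)=\prod_JA$. By a geometric point we mean a map from $\Spa(\kappa,\kappa^+)$, where $\kappa$ is complete and algebraically closed and the valuation ring $\kappa^+$ has any rank.

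\begin{lem}\label{product}
The product $\D_J=\prod_j\D(\bL_{y_j})$ is a free $R_J^+$-lattice in $\cV\otimes R_J$. If two geometric points $s,s':\Spa(\kappa,\kappa^+)\to S_J$ induce the same map to $\tilde U$, then $s^*\D_J=s'^*\D_J$ as $\kappa^+$-lattices in $\cV\otimes\kappa$.
\end{lem}
\begin{proof}
The module $M_J=\prod M_{y_j}$ is free over $A(R_J^+)$ and lies between $\pi^hT\otimes A(R_J^+)$ and $\pi^{-h}T\otimes A(R_J^+)$. Since $R_J$ injects into $\prod_JC$, an element of $B_{dR}(R_J)$ which has no pole at any $j$ lies in $B_{dR}^+(R_J)$. Thus $M_J\subset\cD\otimes B_{dR}^+(R_J)$. The same holds for the duals, so a basis of $M_J$ is a basis of $\cD\otimes B_{dR}^+(R_J)$. Reducing modulo $\xi$ proves the first assertion.

For the second, it is enough to show that the base changes $M_s$ and $M_{s'}$ of $M_J$ agree inside $T\otimes A(\kappa^+)[1/\pi]$. The three relations of (\ref{coordinates}) hold over the product $A(R_J^+)$, hence at both $s$ and $s'$, where the $a_i$ and $b_i$ take the same values. For $m\in M_s$ we get
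$$p^{2c}m\in\sum_ib_i(m)a_i+\pi^hT\otimes A(\kappa^+)\subset M_{s'}.$$
As $A(\kappa^+)/\pi$ has no $p$-torsion, neither does $M_{s'}[1/\pi]/M_{s'}$. Therefore $m\in M_{s'}$, and we conclude by symmetry.
\end{proof}

\begin{prop}\label{interior}
The integral frames over $U$ are exactly the $\Qpb$-points of a quasi-compact open subspace $O\subset\bar P|_U$, and $O\to U$ is surjective.
\end{prop}
\begin{proof}
Applying (\ref{product}) to the family of all marked points shows that the lattices $\D(\bL_y)$ and their duals are uniformly bounded. So all integral frames lie in an affinoid open $P_0\subset\bar P|_U$.

Now let $J$ be the set of all $(y,e)$, where $y$ is a marked point and $e\in P_0(\Qpb)$ lies over the same point of $U$. The frames $e$ define a map $f:S_J\to P_0$. Its image is pro-constructible and contains all classical points. These are dense in the constructible topology \cite[\S4]{hub}, so $f$ is surjective. Let $S^+\subset S_J$ be the locus where the frame $f$ carries $V\otimes\cO^+$ onto $\D_J\otimes\cO^+$. It is a quasi-compact open, defined by the integrality of a matrix and its inverse.

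We claim that $S^+$ is a union of fibres of $f$. Two points in one fibre are the images of the closed point under geometric points $s,s':\Spa(\kappa,\kappa^+)\to S_J$ with $fs=fs'$. The induced maps to $\tilde U$ differ by an element of $\Gamma$. But $\Gamma$ acts on $J$, and so on $S_J$, preserving $f$ and $S^+$. We may thus assume that the two maps to $\tilde U$ agree, and the claim follows from (\ref{product}).

Hence $O=f(S^+)$ and its complement $f(S_J\setminus S^+)$ are both pro-constructible, so $O$ is constructible. It is stable under generisation, because maps of analytic adic spaces are generising. It is therefore a quasi-compact open. The point $(y,e)$ of $S_J$ lies in $S^+$ exactly when $e$ is integral, which identifies $O(\Qpb)$. Finally, the image of $O$ in $U$ is pro-constructible and contains all classical points by (\ref{orbit}), so it is $U$.
\end{proof}

\subsection{Punctured disc case}

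Let $\Delta$ be the closed unit disc over a $p$-adic field $L$, with coordinate $q$ and with the log structure of the origin. The constants below do not depend on $L$ or on $\bL$.

\begin{prop}\label{disc}
Given $p$, $n$ and $h$, there are $m\ge1$ and $\rho>0$ with the following property. Let $\bL$ be a Kummer \'etale $\Zp$-local system of rank $n$ on $\Delta$ with unipotent monodromy, which is de Rham away from the origin with weights in $[-h,h]$. Suppose that $\bL/p^m$ is constant, and that $D_{dR,\log}(\bL)$ has a basis $f$ with $\nabla f=f\nu\,dq/q$ for a nilpotent $\nu\in M_n(L)$. Then the lattice
$$f(x)^{-1}\D(\bL_x)\subset C^n$$
is the same for all $x\in\Qpb$ with $0<|x|\le\rho$.
\end{prop}

\subsubsection{}
We first set up the rings needed for the proof. Put $\sigma=2/3$ and $I=[\sigma,p\sigma]$. Let $B_I$ be the completion of $A[1/p,1/[p^\flat]]$ for $|\cdot|=\sup_{s\in I}|\cdot|_s$, and define $B_{\{\sigma\}}$ similarly. The norms $|\cdot|_s$, and hence $|\cdot|$, extend to $B_I[1/t]$.

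The only integral power of $p$ in $I$ is $1$. So $\varphi^{-1}(\pi)$ is a unit of $B_I$, and $t$ generates a maximal ideal of $B_I$ with completion $B_{dR}^+$ and is a unit of $B_{\{\sigma\}}$. An element $b\in B_I$ with $\varphi(b)=p^db$ in $B_{\{\sigma\}}$ is a section of $\cO(d)$ on the Fargues--Fontaine curve, and therefore lies in $B^+$. For these facts see \cite[Ch. 2, 4.1.3]{ff}.

Let $\tilde\Delta$ be the perfectoid disc obtained from $\Delta_C$ by adjoining all roots of $q$. Let $\tau$ be the generator of its Galois group $\hat\Z(1)$ given by a system of roots of unity extending $\epsilon$, and put $Q=[q^\flat]$. The ring $\cA=\bB_I(\tilde\Delta)$ consists of the series $\sum_{a\in\Q_{\ge0}}b_aQ^a$ with $b_a\to0$ in $B_I$, with the supremum norm, and $\tau Q^a=[\epsilon^a]Q^a$. Elements of $\bB_{dR}^+(\tilde\Delta)$ have similar expansions, convergent modulo each power of $t$.

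Write $\cA=\cA_0\oplus\cA_1$, where $\cA_0$ involves the integral exponents and $\cA_1$ the others. For $a\notin\Z$ the element $[\epsilon^a]-1$ divides $\varphi^{-1}(\pi)$ in $A$. So $\tau-1$ is invertible on $\cA_1$, and its inverse has norm at most a constant $c_1\geq 1$ depending only on $p$.

\begin{proof}[Proof of (\ref{disc})]
\emph{Step 1: a basis on which $\tau$ acts by a power series.} Locally on $\tilde\Delta$, lift the constant basis of $\bL/p^m$ to a basis $\ell$ of $\bL$. For $p^{-m}\le\eta<1$, call a basis of $\bL\otimes\bB_I$ \emph{$\eta$-close} if its matrix with respect to $\ell$ is within $\eta$ of the identity. This is independent of $\ell$ and preserved by $\tau$.

The sheaf $\bL\otimes\bA_{\inf}$ is a limit of iterated extensions of $\hat\cO^{\flat+}$, so its $H^1$ on $\tilde\Delta$ is almost zero, as in \cite[6.5]{sch}. Hence $[p^\flat]$ times the constant basis lifts from $\bL\otimes\bA_{\inf}/p^m$ to global sections of $\bL\otimes\bA_{\inf}$. Dividing by $[p^\flat]$, we obtain for $m>p$ a global $p^{p-m}$-close basis $v$. Write $\tau v=v(1+R)$, so that $R\in M_n(\cA)$ and $|R|\le p^{p-m}$.

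We look for $Z\in M_n(\cA_1)$ and $R'\in M_n(\cA_0)$ with $(1+R)(1+\tau Z)=(1+Z)(1+R')$. With subscripts denoting components, this says
$$R'=(R+R\,\tau Z)_0,\qquad Z=(\tau-1)^{-1}\bigl(ZR'-(R+R\,\tau Z)_1\bigr).$$
Put $\delta=p^{-8h-2}$ and choose $m$ with $c_1p^{p-m}\le\delta$. After substituting for $R'$, the right side of the second equation is a contraction of the unit ball of $M_n(\cA_1)$, with values of norm at most $\delta$. So a solution exists. Replacing $v$ by $v(1+Z)$, we have a $\delta$-close basis with
$$\tau v=vU,\qquad U=\sum_{j\in\Z_{\ge0}}U_jQ^j\in M_n(\cA_0),\qquad |U-1|<1.$$

\emph{Step 2: a normal form with bounded poles.} Over $\tilde\Delta$ the sheaf $\cO\bB_{dR,\log}$ contains $\log(q/Q)$, and its horizontal sections form $\bB_{dR}$ \cite[\S\S2.3--2.4]{dllz}. Therefore
$$\tilde f=f\exp(-\nu\log(q/Q))$$
is a basis of $\bL\otimes\bB_{dR}$, its dual basis being given by the same formula for $\bL^\vee$. We have $\tau\tilde f=\tilde f\exp(t\nu)$. At a point of $\tilde\Delta(C)$ above a nonzero $x\in\Qpb$, it gives a basis of $\Xi_x$ lifting $f(x)$.

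Write $\tilde f=v\Pi$. The matrices $t^h\Pi^{\pm1}$ have no pole at any of these points, so they have entries in $\bB_{dR}^+(\tilde\Delta)$. Let $\Pi_0$ be the constant term of $\Pi$. From $U\tau(\Pi)=\Pi\exp(t\nu)$ we see that $U_0=\Pi_0\exp(t\nu)\Pi_0^{-1}$ is unipotent, and that $\Phi=\Pi\,\Pi_0^{-1}=\sum\Phi_aQ^a$ satisfies
$$U\tau(\Phi)=\Phi U_0,\qquad\Phi_0=1,\qquad t^{2h}\Phi_a\in M_n(B_{dR}^+).$$
Comparing coefficients gives, with $j$ running over integers,
\begin{equation}\label{recursion}
([\epsilon^a]\Ad U_0-1)\Phi_a=-\sum_{1\le j\le a}[\epsilon^{a-j}]\,U_j\Phi_{a-j}U_0^{-1}.
\end{equation}
For $a>0$ the operator on the left is the nonzero scalar $[\epsilon^a]-1$ plus a nilpotent operator. By induction on the integer part of $a$, we get $\Phi_a=0$ for $a\notin\Z$. For integers $j>0$ the scalar $[\epsilon]^j-1$ is a unit of $B_I[1/t]$. So $\Phi_j$ has entries in $B_I[1/t]$, and the bound on its pole gives $t^{2h}\Phi_j\in M_n(B_I)$.

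Since $\varphi^k(\pi)/p^k\to t$, there is a constant $c_2$ with $|([\epsilon]^j-1)^{-1}|\le c_2|j|_p^{-1}$. The nilpotent operator above has norm at most $1$, and its $2n$-th power is zero. Thus \eqref{recursion} yields
$$|\Phi_j|\le(c_2^j\,|j!|_p^{-1})^{2n}\le c_3^j$$
with $c_3$ depending only on $p$ and $n$. Choose $\rho\in p^\Z$ with $c_3\rho^\sigma\le\delta$. On $\tilde\Delta_\rho=\{|q|\le\rho\}$ the series $t^{2h}\Phi$ converges in $M_n(\bB_I)$, and $|\Phi-1|\le\delta$.

\emph{Step 3: comparison with the origin.} Let $o\in\tilde\Delta(C)$ be the origin. The stalk $T_o=\bL_o$ has a unipotent action of $\tau$. Let $\Xi_o$ be the span of $\tilde f(o)$, so that $(T_o,\Xi_o)$ is bounded by $h$. Consider
$$w=v\,\Phi\,v(o)^{-1},$$
a section of $\Hom(T_o,\bL)\otimes t^{-2h}\bB_I$ over $\tilde\Delta_\rho$. It is $\tau$-invariant, it is the identity at $o$, and it is invertible over $\bB_{\{\sigma\}}$. Hence $w^{-1}\varphi(w)$ is a $\tau$-invariant series $\sum w_aQ^a$ with $w_a\in\End(T_o)\otimes B_{\{\sigma\}}$ and $w_0=1$. Unipotence forces $w_a=0$ for $a>0$, so $\varphi(w)=w$.

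Let $g$ be the value of $w$ at a point above $x$, written in bases lifting the constant basis modulo $p^m$. We have shown that $g$ is $\varphi$-invariant, so $g\in t^{-2h}M_n(B^+)$, and that $|g-1|_1\le\delta$. Since $\Phi=\Pi\,\Pi_0^{-1}$, it takes $\tilde f(o)$ to $\tilde f(x)$. By (\ref{rigid}),
$$\tilde f(o)^{-1}\D(T_o,\Xi_o)\subset f(x)^{-1}\D(\bL_x).$$
The same argument for $\bL^\vee$ gives the opposite inclusion, and the left side does not depend on $x$.
\end{proof}

\subsection{Boundary case}

\begin{proof}[Proof of (\ref{local})]
By (\ref{interior}) we may assume that $z$ lies on exactly $r\ge1$ boundary components. Take $m$ from (\ref{disc}). After extracting roots of local equations for these components, $\bL/p^m$ extends across them by Abhyankar's lemma. By (\ref{reduction}) we may thus assume that $\bL/p^m$ is constant near $z$ and that $\bar P$ has a section $e$ there. By Kiehl's theorem \cite[1.18]{kie}, $z$ has a neighbourhood $Z\times\Delta^r$, where $Z$ is a smooth affinoid, $z\in Z\times\{0\}$, and the boundary is $q_1\cdots q_r=0$.

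View $e$ as a basis of $\cV$. Write the matrix of the Euler operator $\sum_i\nabla_{q_i\partial/\partial q_i}$ as $\sum_jN_j$, with $N_j$ homogeneous of degree $j$ in the $q_i$. Then $N_0$ is nilpotent. Define $F_0=1$ and
$$(j+\ad N_0)F_j=-\sum_{i<j}N_{j-i}F_i.$$
We have $|F_j|\le c^j|j!|_p^{-2n}$ for some $c$. So after shrinking and rescaling the polydisc, $F=\sum F_j$ converges and is invertible.

In the basis $f=eF$ the Euler operator has matrix $N_0$, so its generalised kernel is the $\cO(Z)$-span of $f$. Each $\nabla_{q_i\partial/\partial q_i}$ commutes with the Euler operator, hence acts on $f$ by a matrix over $\cO(Z)$, namely its nilpotent residue. We may therefore apply (\ref{disc}) in one variable at a time. For $u\in Z(\Qpb)$ and $0<|q_i|\le\rho$ it shows that
$$\D(\bL_{(u,q)})=f(u,q)\Lambda_u$$
for a lattice $\Lambda_u\subset C^n$ independent of $q$.

Applying (\ref{interior}) along one quasi-compact slice $Z\times\{q\}$, we find $k$ with $p^k\cO_C^n\subset\Lambda_u\subset p^{-k}\cO_C^n$ for all $u$. On a smaller polydisc $\Delta'$ we have $F^{\pm1}\equiv1$ modulo $p^{2k}$, and so $\D(\bL_{(u,q)})=e(u,q)\Lambda_u$. Thus, in the trivialisation of $\bar P$ given by $e$, the set of integral frames above $(u,q)$ depends only on $u$.

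Choose $q\in\Delta'(\Qp)$ with nonzero coordinates. By (\ref{interior}) there is an open $O'$ as in the theorem over the slice $Z\times\{q\}$. Then $O'\times\Delta'$ has the required property, and its image contains $z$.
\end{proof}

\subsection{Fontaine--Laffaille case}

\subsubsection{}\label{faltings}
Let $\bar\cY$ be smooth and proper over the integers of an unramified $p$-adic field, with a relative strict normal crossings divisor, and let $Y$ be the generic fibre of its complement. Let $\cM$ be a locally free logarithmic Fontaine--Laffaille module on $\bar\cY$ with weights in $[0,a]$, where $a\le p-2$. Faltings \cite[II, 2.6, 2.6$'$]{fal} attaches to $\cM$ a $\Zp$-local system $\bT$ on $Y$, which we normalise to be covariant in $\cM$. It is de Rham, with logarithmic de Rham bundle $\cM[1/p]$.

A point $y\in Y(\Qpb)$ extends to an $\cO_C$-point of $\bar\cY$, and so gives a lattice $y^*\cM$. Let $\cM_y$ be the value of the log crystal $\cM$ on $A_{crys}\to\cO_C$ at this point. The de Rham comparison at $y$ is induced by Faltings's $\varphi$-equivariant inclusions
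$$t^a\,\bT_y\otimes A_{crys}\subset\cM_y\subset\bT_y\otimes A_{crys}.$$

\begin{lem}\label{fl}
If $p>4a+2$, then $\D(\bT_y)=y^*\cM$ for every $y\in Y(\Qpb)$.
\end{lem}
\begin{proof}
For $i\ge p$ the number $p^i/i!$ is divisible by $p^{p-1}$. Hence (\ref{trunc}) gives
$$A_{crys}\subset A+p^{p-1}A_{\max}\subset A+\pi^{2a+1}B^+.$$
As $t/\pi$ is a unit of $A_{crys}$, the elements of $\cM_y$ and of $\cM_y^\vee$ have coordinates in $A[1/\pi]+\pi^{a+1}B^+$. Both modules are $\varphi$-stable after inverting $p$. So (\ref{approx}) shows that $y^*\cM\subset\D(\bT_y)$ and $(y^*\cM)^\vee\subset\D(\bT_y)^\vee$.
\end{proof}

\section{Integral models for the standard principal bundle}

\subsection{Review of characteristic zero}

\subsubsection{}
Let $(G,\fX)$ be a Shimura datum with reflex field $E$. Let $G^c$ be the quotient of $G$ by the smallest subtorus $Z_s\subset Z(G)^\circ$ such that $Z(G)^\circ/Z_s$ has the same split rank over $\Q$ and over $\mathbb{R}$. When $Z(G)^\circ$ splits over a CM field, this is the group used in \cite{lov}. Fix a neat level $K$ and put $X=\Sh_K(G,\fX)$.

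The standard principal bundle $P\to X$ is a $G^c$-torsor defined over $E$, with a regular flat connection and an equivariant map $\gamma:P\to Gr_\mu$ to the compact dual. It is pulled back from the datum for $G^c$, for which it is constructed in \cite[III]{milne}.

Fix a smooth projective compactification $\bar X$ with strict normal crossings boundary, for instance a suitable toroidal one. Local monodromies are quasi-unipotent, hence unipotent by neatness. Deligne's canonical extension is then an exact tensor functor which commutes with pullback, and it defines a torsor $\bar P\to\bar X$. The map $\gamma$ extends to $\bar P$ by Schmid's nilpotent orbit theorem.

We regard all of these as $\Q$-schemes, so that $\Qpb$-points account for every place of $E$ above $p$.

\subsubsection{}
Fix a smooth affine model $\cG/\Z$ of $G^c$, with parahoric identity component at each prime, such that $K$ maps into $\cG(\hat\Z)$. To see that one exists, spread out $G^c$, and at each of the finitely many remaining primes glue in the Bruhat--Tits stabiliser scheme of a point of the extended building fixed by $K$. The tower at $p$ gives a $\cG(\Zp)$-torsor on $X$, and hence local systems $\bL_p(V)$ for $V\in\Rep\cG_\Zp$.

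\begin{thm}[{\cite[1.2]{lz}, \cite[5.3.1, \S5.4]{dllz}}]\label{dr}
The $\bL_p(V)$ are de Rham on $X_\Qp$, and the torsor defined by $V\mapsto D_{dR,\log}(\bL_p(V))$ is canonically isomorphic to $\bar P_\Qp$ with its connection. The isomorphism is compatible with Hecke operators and with morphisms of Shimura data. At a special point it is the comparison isomorphism for the corresponding CM motives.
\end{thm}

We are thus in the situation of (\ref{setup}) at every prime, and may speak of integral frames in $P(\Qpb)$.

\subsection{Definition of canonical models}

\subsubsection{}\label{definition}
An \emph{integral canonical model} of $\bar P$ is a normal, flat, separated $\cO_E$-scheme $\cP$ of finite type, with an action of $\cG$ and an equivariant identification $\cP_E\cong\bar P$, such that:
\begin{enumerate}
\item for every $p$, the set $\cP(\Zpb)\cap P(\Qpb)$ is the set of integral frames;
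\item the stack $\cS=[\cP/\cG]$ is proper over $\cO_E$.
\end{enumerate}

We also need a version over a given base. Let $\cY$ be a normal flat $\Z$-scheme of finite type, with a map $\cY_\Q\to\bar X$ under which the preimage of $X$ is dense. A $\cG$-torsor on $\cY$ extending the pullback of $\bar P$ is \emph{canonical} if, for every $p$, each of its $\Zpb$-points with generic point above $X$ is an integral frame.

At unramified points of a smooth model at hyperspecial level, this is the lattice property of \cite[\S4.4]{lov}. Although we shall not use it, the prismatic refinement in \cite{iky} shows that Lovering's torsors have the property at ramified points as well. By the next lemma they then agree with ours on a common modification of the base.

\begin{lem}\label{unique}
Let $\cY$ be as above.
\begin{enumerate}
\item Every closed point of $\cY$ is the reduction of a $\Zpb$-point with generic point above $X$. A function on $\cY_\Q$ which is integral at all such points, for all $p$, is regular on $\cY$.
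\item A canonical torsor on $\cY$ is unique up to unique isomorphism.
\end{enumerate}
\end{lem}
\begin{proof}
A closed point lifts to a $\Zpb$-point by flatness, and a small $p$-adic perturbation moves the lift into any given dense open of $\cY_\Q$. If a function $f$ is not regular then, by normality, it has a pole along a component of a closed fibre. At a general closed point of this component $1/f$ is regular and vanishes, so $f$ is not integral at a lift of that point.

For (2), trivialise two canonical torsors \'etale locally. Their generic identification is given by an element of $\cG(\cY_\Q)$. This is integral at all the points in (1) by (\ref{orbit}), so it lies in $\cG(\cY)$.
\end{proof}

\begin{prop}\label{extend}
Let $\cP$ be an integral canonical model, and $\cZ$ a separated $\cO_E$-scheme of finite type with an action of $\cG$. Let $f:\bar P\to\cZ_E$ be an equivariant map taking integral frames into $\cZ(\Zpb)$ for every $p$. Then $f$ extends to an integral canonical model $\cP'$ which is proper over $\cP$.
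\end{prop}
\begin{proof}
Let $\cP'$ be the normalisation of the closure of the graph of $f$ in $\cP\times\cZ$. The smooth group $\cG$ acts on it, and every integral frame lies in $\cP'(\Zpb)$. By Nagata's theorem $\cP'$ is a dense open in a normal scheme $\cP''$ proper over $\cP$. A closed point of $\cP''$ lifts to a $\Zpb$-point with generic point in $P$. This point is integral on $\cP$, so it is an integral frame and lies in $\cP'(\Zpb)$. By separatedness the closed point lies in $\cP'$. Hence $\cP'=\cP''$, and both conditions of (\ref{definition}) pass from $\cP$ to $\cP'$.
\end{proof}

\subsubsection{}\label{functorial}
Taking $\cZ$ to be a second integral canonical model shows that any two are dominated by a third. Taking $\cZ$ to be a proper $\cG$-equivariant model of $Gr_\mu$ extends $\gamma$.

Next, consider a morphism of Shimura data which respects the levels, the integral group schemes and the compactifications. It preserves integral frames by (\ref{dr}), so it extends to suitable models. A Hecke operator $g\in G(\Af)$ preserves integral frames at each $p$ for which $g_p$ maps into $\cG(\Zp)$. For compatible compactifications it therefore extends in the same way after inverting the finitely many other primes.

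\subsection{Almost all primes}

Spread out $\bar X$ to a smooth projective scheme $\cX_N$ over $\cO_E[1/N]$ with relative strict normal crossings boundary. Spread out $\bar P$ to a $\cG$-torsor $\cP_N$ on it with logarithmic connection.

\begin{prop}\label{almost}
After enlarging $N$, the torsor $\cP_N$ is canonical.
\end{prop}

The proof uses the following theorem of Esnault and Groechenig \cite[A.4, A.22]{eg1}. For its logarithmic form see also \cite{eg2} and \cite[\S5]{hkkp}.

\begin{thm}\label{eg}
Let $Y$ be a smooth geometrically connected variety over a number field $F\subset\mathbb{C}$, with a smooth projective normal crossings compactification. Suppose that $H^1(Y(\mathbb{C}),\End\mathbb{W})=0$ for every irreducible complex local system $\mathbb{W}$ with unipotent monodromy at infinity. Let $\cE$ be a spreading out of an absolutely irreducible flat logarithmic connection of rank $r$ with nilpotent residues.

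Then at almost every place of $F$, after an unramified extension, there is a locally free logarithmic Fontaine--Laffaille module with weights in $[0,r-1]$ and with an action of some $\Z_{p^f}$, one of whose eigensummands for this action is $\cE$.
\end{thm}

\begin{proof}[Proof of (\ref{almost})]
Let $V$ be a representation of $G^c$ of rank $n$ with a $K$-stable lattice, and $\cV$ a spreading out of the associated bundle on $\bar X$. By (\ref{orbit}) it is enough to show that for almost all $p$
\begin{equation}\label{goal}
\D(\bL_p(V)_x)=x^*\cV\qquad\text{for all }x\in X(\Qpb).
\end{equation}
This assertion does not depend on the lattice or on the spreading out, and it passes to direct summands. Since canonical extensions commute with pullback, it is independent of $\bar X$, is preserved by pullback along morphisms of Shimura data, and can be checked at a smaller level.

\emph{Step 1: reduction to higher rank.} We may assume $G=G^c$. Write $G^{ad}=\prod\Res_{F_i/\Q}G_i$ with the $G_i$ absolutely simple, and choose a real quadratic field $F'$ contained in no $F_i$. Let $G'$ be the subgroup of $\Res_{F'/\Q}G_{F'}$ generated by its derived group and by $G$. Then $(G,\fX)$ embeds in a Shimura datum for $G'$. We have $G'=G'^c$, and every $\Q$-simple factor of $G'^{ad}$ has real rank at least two. As $V$ is a summand of the restriction of a representation of $G'$, we may replace $G$ by $G'$.\footnote{Enlarging the group by a Weil restriction is a standard device. A reduction to higher rank is also used to prove crystallinity at almost all primes in \cite[4.8]{adelic}.}

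Replace $X$ by a geometrically connected component, defined over a number field $F$. By Margulis's theorem \cite[IX.6.15]{mar} and the Hochschild--Serre spectral sequence, $H^1$ of every complex local system on $X(\mathbb{C})$ vanishes. So (\ref{eg}) applies.

\emph{Step 2: one special point.} Enlarging $F$, choose a special point $x_0\in X(F)$. We follow \cite[\S4.2]{lov}. The motive at $x_0$ is cut out by an absolute Hodge projector from a tensor construction on $H^1$ of a CM abelian variety. For almost all $p$ the abelian variety has good reduction, the projector is integral in the \'etale and de Rham realisations, and its images are $\bL_p(V)_{x_0}$ and $x_0^*\cV$. The comparison isomorphism respects the projector by \cite{bla}, and $\D$ takes the integral \'etale $H^1$ to the integral de Rham $H^1$ by \cite[1.8]{bms}. Thus \eqref{goal} holds at $x_0$ for almost all $p$ and all embeddings $F\to\Qpb$.

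\emph{Step 3: from $x_0$ to every point.} The monodromy of $\cV$ is semisimple. Enlarging $F$ and $N$, write $\cV=\bigoplus_i\cE_i^{\oplus m_i}$ with the $\cE_i$ absolutely irreducible and pairwise non-isomorphic. The image $\mathfrak{A}$ of $\Z[\pi_1(X(\mathbb{C}))]$ in the endomorphisms of the Betti lattice is an order in a semisimple algebra. So for almost all $p$, the algebra $\mathfrak{A}\otimes\Z_p^{ur}$ is a product of matrix algebras of sizes at most $n$. Take such a $p>4n+2$, large enough for Step 2 and (\ref{eg}), and fix an embedding $F\to\Qpb$. Put $\bL=\bL_p(V)$.

Fix $i$. Let $\cM$ be the module which (\ref{eg}) attaches to $\cE_i$, over an unramified field $L$. Let $\varepsilon\in\Z_{p^f}\otimes\cO_L$ be the idempotent cutting out $\cE_i$, and let $\bT$ be the local system of (\ref{faltings}). Let $H$ and $H'$ be the modules of maps $\bT\to\bL$ and $\bL\to\bT$ over $X_{\Qpb}$. By the de Rham comparison theorem \cite[1.1]{dllz} in degree zero, they are lattices in de Rham representations, and
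$$D_{dR}(H[1/p])=\Hom_\nabla(\cM_L,\cV_L),\qquad D_{dR}(H'[1/p])=\Hom_\nabla(\cV_L,\cM_L),$$
compatibly with composition.

The endomorphism $\varepsilon$ of $\cM_L$ factors through $\cV_L$. Hence $\bT\otimes_{\Z_{p^f}}B_{dR}$ is a summand of $\bL\otimes B_{dR}$ as a representation of the geometric fundamental group. It follows that the geometric monodromy acts on $\bT$ through $\mathfrak{A}\otimes\Zp$. Over $\Z_p^{ur}$ both $\bT$ and $\bL$ are therefore sums of standard modules for matrix algebras of size less than $p$. So the pairing $H\times H'\to\Zp$ given by the trace of the composite is perfect.

Consequently $\D(H)$ and $\D(H')$ are dual under the trace pairing. They are stable under $\varepsilon$ by functoriality, so the lattices
$$\Lambda=\D(H)\varepsilon\subset\Hom_\nabla(\cE_i,\cV)_C=C^{m_i},\qquad
\Lambda'=\varepsilon\D(H')\subset\Hom_\nabla(\cV,\cE_i)_C=C^{m_i}$$
are dual too. The pairing between them is the standard one multiplied by the rank of $\cE_i$, which is a unit.

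Apply $\D$ to the evaluation maps $H\otimes\bT_x\to\bL_x$ and $H'\otimes\bL_x\to\bT_x$. By (\ref{fl}), for every $x$ we get
$$\Lambda\cdot x^*\cE_i\subset\D(\bL_x),\qquad\Lambda'\cdot\D(\bL_x)\subset x^*\cE_i.$$
At $x=x_0$ this shows that $\Lambda$ and $\Lambda'$ lie in $\cO_C^{m_i}$, so by duality both equal $\cO_C^{m_i}$. Letting $i$ vary, the two inclusions now give $x^*\cV\subset\D(\bL_x)\subset x^*\cV$ for every $x$.
\end{proof}

\subsection{General case}

\subsubsection{}
Fix $N$ as in (\ref{almost}). Treating one component at a time, assume that $\bar X$ is connected, and let $\Omega$ be an algebraic closure of its function field. A \emph{cover} is a normal integral projective $\Z$-scheme $\cY$ such that $\cY[1/N]$ is the normalisation of $\cX_N$ in a finite subextension of $\Omega$. Each finite subextension has a cover, obtained by normalising a projective closure of $\cX_N$. Finitely many covers are dominated by one whose field is Galois and on which the Galois group acts: normalise the closure of the generic point in the product of all their conjugates.

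\begin{lem}\label{valuation}
For every valuation ring $W$ of $\Omega$ there is a cover $\cY$ on which the centre of $W$ has an open neighbourhood carrying a canonical torsor.
\end{lem}
\begin{proof}
If $N$ is a unit in $W$, use $\cP_N$. Otherwise $W$ has residue characteristic $p\mid N$. Let $x$ be the centre of $W[1/p]$ on the normalisation of $\bar X$ in $\Omega$. The local ring at $x$ is henselian, and its residue field $\kappa$ is algebraically closed. The ring $W$ induces a valuation on $\kappa$ for which $p$ is topologically nilpotent, and so defines a point $z\in\bar X_\Qp^{ad}$.

By (\ref{local}) some point of $O$ lies above $z$. Approximating the functions which define a rational neighbourhood of it, we find a Zariski open $P'\subset\bar P$ and finitely many $f_i\in\cO(P')$ such that the locus $\{|f_i|\le1\}$ contains this point and lies in $O$. Thus the fibre $P'_x$ has a point satisfying $|f_i|\le1$ in a valued extension of $\kappa$. By the model completeness of algebraically closed valued fields \cite{rob}, it has such a point in $\kappa$.

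By smoothness this point lifts to the local ring at $x$. It therefore comes from a section $e:U\to P'$ over an open neighbourhood $U$ of the image of $x$ in the generic fibre of some cover $\cY_0$. We have $f_i(e)\in W$.

Let $\Spec R\subset\cY_0$ be an affine neighbourhood of the centre of $W$. Choose $g\in R$ with $g(x)\ne0$ such that $\Spec R[1/g]_\Q\subset U$ and each $r_i=gf_i(e)$ lies in $R$. As $g$ is a unit of $W[1/p]$, we have $p^k/g\in W$ for some $k$. Extend the ideal $(g,r_i,p^k)$ to a coherent ideal on $\cY_0$ containing $p^k$, and let $\cY$ be its normalised blow-up, which is again a cover.

Let $\cU\subset\cY$ be the open on which $g$ generates the ideal over $\Spec R$. It contains the centre of $W$, its generic fibre lies in $U$, and the $f_i(e)$ are regular on it. So at every $\Zpb$-point of $\cU$ above $X$, the section $e$ is an integral frame. After removing finitely many fibres at primes other than $p$, the section $e$ extends to a section of $\cP_N$ over $\cU[1/p]$. The trivial torsor on $\cU$ generated by $e$ is then canonical.
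\end{proof}

\begin{thm}\label{main}
The bundle $\bar P$ has a quasi-projective integral canonical model $\cP$ with $\cP[1/N]=\cP_N$. The stack $\cS=[\cP/\cG]$ has finite diagonal and projective coarse space, and it admits a finite surjection from a normal projective scheme.
\end{thm}
\begin{proof}
The Riemann--Zariski space of $\Omega$ is quasi-compact, so finitely many of the neighbourhoods in (\ref{valuation}) contain the centres of all valuation rings. Let $\cY$ be a Galois cover, with group $H$, dominating the covers involved. Each point of $\cY$ is the centre of a valuation ring, so $\cY$ carries canonical torsors Zariski locally. By (\ref{unique}) they glue to a canonical torsor $\cQ\to\cY$, and the action of $H$ extends to $\cQ$.

The scheme $\cQ$ is affine over $\cY$, hence quasi-projective. Put $\cP=\cQ/H$. It is normal, flat and quasi-projective, and by normality it is an $\cO_E$-scheme. Invariants commute with flat base change, so $\cG$ acts on $\cP$ and $\cP[1/N]=\cP_N$.

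The map $\cQ\to\cP$ is finite and surjective. So a point $e\in P(\Qpb)$ lifts to $\cQ(\Qpb)$, and it is integral on $\cP$ exactly when the lift is integral on $\cQ$. The image of the lift in $\cY$ is always integral, by properness. By (\ref{orbit}), the lift is therefore integral exactly when $e$ is an integral frame.

The action map $\cG\times\cP\to\cP\times\cP$ is affine and of finite type. Its composite with the surjection $\cG\times\cQ\to\cG\times\cP$ is a closed immersion into $\cQ\times\cQ$ followed by a finite map. Hence the action map is universally closed, and so finite. Thus $\cS$ has finite diagonal. It receives the finite surjection $\cY=[\cQ/\cG]\to\cS$, so it is proper. Its coarse space is finite and birational over the normal projective scheme $\cY/H$, and so equals it.
\end{proof}

This proves the first theorem of the introduction.

\subsection{Automorphic vector bundles}

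Let $\mathcal{GR}_\mu$ be any proper flat $\cO_E$-model of $Gr_\mu$ with an action of $\cG$, for example its closure in a flag scheme of a faithful representation of $\cG$.

\begin{thm}
There is an integral canonical model $\cP$ on which $\gamma$ extends to a map $\cP\to\mathcal{GR}_\mu$. For any such model there is an exact tensor functor $\cJ\mapsto\cV(\cJ)$ from $\cG$-equivariant vector bundles on $\mathcal{GR}_\mu$ to vector bundles on $\cS$, which on the generic fibre gives the canonical extensions of the automorphic vector bundles. The module $H^0(\cS,\cV(\cJ))$ is an $\cO_E$-lattice in $H^0(\bar X,\cV(\cJ)_E)$, and it does not depend on $\cP$.
\end{thm}
\begin{proof}
The model exists by (\ref{main}) and (\ref{functorial}). The equivariant bundle $\gamma^*\cJ$ on $\cP$ is by definition a bundle $\cV(\cJ)$ on $\cS$, and over $E$ this is the usual construction. Its sections form a lattice because $\cS$ is proper and flat. By (\ref{unique}), applied on $\cP$, they are exactly the sections over $\bar X$ whose value at each integral frame $e$ lies in $\gamma(e)^*\cJ$. This description does not involve $\cP$.
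\end{proof}

Bundles $\cJ$ defined over a finite extension of $\cO_E$ give bundles on the corresponding base change of $\cS$ in the same way.

\subsection{The need for stacks}

\begin{prop}\label{example}
Let $G=GL_2$ and $\cG=GL_{2,\Z}$, and let $K$ be the principal congruence subgroup of level $3$, which is neat. There is no integral canonical model for which $\cS$ is an algebraic space.
\end{prop}
\begin{proof}
Let $\cA/\Z_3$ be an elliptic curve with supersingular reduction. The image of inertia in $GL(\cA[3])$ is cyclic of order $8$ and contains $-1$. Let $L'=\Q_3(\cA[3])$ and let $L$ be the subfield fixed by $-1$. Then $L'=L(\sqrt\varpi)$ for a uniformiser $\varpi$ of $L$. Let $\chi$ be the quadratic character of $L'/L$. The twist of $\cA_L$ by $\chi$ has rational $3$-torsion, so it gives a point $x\in X(L)$.

Take for $V$ the representation corresponding to $H^1$. Then $\bL_3(V)_x=T\otimes\chi$ with $T$ crystalline. The lattice $\D(T)$ has an $L$-rational basis, while $D_{dR}(\chi)=L\sqrt\varpi$ and $\D(\chi)=\cO_C$. So for the norm defined by $\D(T\otimes\chi)$, every nonzero $L$-rational vector has norm in $|\varpi|^{1/2+\Z}$. In particular this lattice has no $L$-rational basis.

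If $\cS$ were a proper algebraic space, $x$ would extend to an $\cO_L$-point of $\cS$. The fibre of $\cP$ there would be a trivial $GL_2$-torsor, and a section of it would give such a basis.
\end{proof}

\end{document}
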